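\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sharp $L^p$ estimates for the discrete Beurling--Ahlfors transform and mixed second order Riesz transforms, for $p$ large or close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p^*=\max\{p,q\}$, where $q$ is conjugate to $p$. We show that the full Beurling--Ahlfors transform of $\Z^2$ has $L^p$ norm exactly $p^*-1$ once $p^*$ exceeds an absolute constant. The previous bound was $2(p^*-1)$. More generally, for $p^*\ge p_N$, the estimate $p^*-1$ for second order Riesz transforms on products of $N$ cyclic groups extends from diagonal coefficients to all normalised complex symmetric matrices. A restriction on $p$ is necessary: for every $p\ne2$ the norms can grow like $N^{|1/2-1/p|}$, and $p_N\ge e^{c\sqrt N}$ for large $N$. The remaining exponents in the plane are left open.
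\end{abstract}

\section{Introduction}

Few singular integrals have a known $L^p$ norm. The first was the Hilbert transform, by Pichorides \cite{Pic}. Among operators of second order, the real part $R_1^2-R_2^2$ of the Beurling--Ahlfors transform has norm $p^*-1$. The upper bound was derived from Burkholder's martingale inequality by Nazarov and Volberg \cite{NV}, and the lower bound is due to Geiss, Montgomery-Smith and Saksman \cite{GMS}. Iwaniec's conjecture, that the whole transform has this norm too, was recently proved in \cite{Iw}.

Less is known on discrete groups. Domelevo and Petermichl \cite{DP14} obtained the bound $p^*-1$ for the diagonal combinations $\sum\alpha_kR_k^2$, $|\alpha_k|\le1$, on products of cyclic groups. Semi-discrete versions and further sharp inequalities followed in \cite{ADP,DOP}. Mixed derivatives were reached in \cite{DP26}, for coefficient matrices with at most one nonzero entry in each row. Thus the real and the imaginary part of the discrete Beurling--Ahlfors operator each have norm $p^*-1$. For the operator itself, \cite{DP26} records $2(p^*-1)$ as the best available estimate.

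One can also discretise by sampling the kernel. For the Hilbert transform this preserves the norm, by a theorem of Ba\~nuelos and Kwa\'snicki \cite{BKw}. Ba\~nuelos and Kim \cite{BKi} conjectured the same for second order Riesz transforms. Tang and Xu \cite{TX} disproved this for fixed $p$ in high dimension.

We prove that in each fixed dimension the Euclidean bound $p^*-1$ holds for all these discretisations, with arbitrary normalised coefficients, provided $p^*$ is large. A comparison going back to M.~Riesz (see \cite{CZ}) writes a discrete operator as a compression of the Euclidean one plus a summable kernel. This costs an additive constant in the norm. Our main observation is that the cost can be absorbed. For $p$ close to $1$, Burkholder's function leaves enough room to pay for one final martingale step that violates differential subordination by an arbitrary fixed factor. An error kernel with the right symmetry is dominated by such a step.

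The dimension cannot be ignored here. It is known from Lust-Piquard \cite{LP} that discrete Riesz vectors have dimension-free bounds for $p\ge2$ but not for $p<2$. For full coefficient matrices we find growth with the dimension at every $p\neq2$, in contrast with \cite{DP14,DP26}.

\section{Definitions and main results}

Let $\G$ be a product of $N$ cyclic groups, finite or infinite, with generators $e_1,\dots,e_N$. Put
\[
\partial_+^kf(n)=f(n+e_k)-f(n),\qquad \partial_-^kf(n)=f(n)-f(n-e_k),\qquad
\Delta=\sum_k\partial_+^k\partial_-^k,
\]
and $R_\pm^k=\partial_\pm^k(-\Delta)^{-1/2}$. On a finite group, $R^k_\pm$ annihilates constants. All functions are complex valued. For a complex matrix $A=(a_{kl})$ with $A=A^T$, let
\[
R_A^2=\sum_{k,l=1}^Na_{kl}R_+^kR_-^l,\qquad
r(A)=\max\{|v^TAv|:\ v\in\R^N,\ |v|=1\}.
\]
By polarisation, $|a_{kl}|\le r(A)$. We call $A$ \emph{balanced} if the maximum is attained at two vectors where $v^TAv$ takes opposite values.

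Diagonal matrices give the operators of \cite{DP14}, with $r(A)=\max|a_{kk}|$. The discrete Beurling--Ahlfors operator of \cite{DP26} is
\[
B=R_+^1R_-^1-R_+^2R_-^2-i\,(R_+^1R_-^2+R_-^1R_+^2)=R^2_{A_B},\qquad
A_B=\begin{pmatrix}1&-i\\-i&-1\end{pmatrix}.
\]
As $v^TA_Bv=(v_1-iv_2)^2$, this matrix is balanced and $r(A_B)=1$. We have two main results.

\begin{theorem}\label{T:main}
For every $N$ there is $p_N<\infty$ such that, whenever $p^*\ge p_N$,
\[
\|R_A^2\|_{L^p(\G)\to L^p(\G)}\le r(A)\,(p^*-1)
\]
for all $\G$ and all $A$ as above. Equality holds if $\G=\Z^N$ and $A$ is balanced. In particular,
\[
\|B\|_{L^p(\Z^2)\to L^p(\Z^2)}=p^*-1\qquad\text{for }p^*\ge p_2 .
\]
\end{theorem}

\begin{theorem}\label{T:dim}
\textup{(a)} For every $N$ there is a real symmetric $A$ with $r(A)\le1$ such that
\[
\|R_A^2\|_{L^p(\Z^N)\to L^p(\Z^N)}\ge\tfrac1{10}N^{|1/2-1/p|},\qquad 1<p<\infty .
\]
\textup{(b)} There is $c>0$ such that, for all large $N$, any threshold $p_N$ for which Theorem~\ref{T:main} holds satisfies $p_N\ge e^{c\sqrt N}$.
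\end{theorem}

So the extension of \cite{DP14} to all matrices is false in high dimension for each $p\ne2$, and true in each dimension for large $p^*$. We do not decide whether $\|B\|=p^*-1$ for \emph{all} $p$. Our proof gives no useful numerical value of $p_2$.

Theorem~\ref{T:main} depends very little on the choice of differences. To say this precisely, write $\hat f(\xi)=\sum_nf(n)e^{-in\cdot\xi}$ for $\xi\in\T^N=(\R/2\pi\Z)^N$. Let $T_m$ be the operator on $\Z^N$ with symbol $m$. Let $T_A$ be the operator on $\R^N$ with symbol
\[
m_A(\xi)=-\xi^TA\xi/|\xi|^2 .
\]
We say that $m$ \emph{discretises} $T_A$ if $m$ is smooth on $\T^N\setminus\{0\}$ and
\begin{align}
&m(\xi)=e^{i\zeta\cdot\xi}\,m(-\xi)\quad\text{for some fixed }\zeta\in\Z^N,\label{e:sym}\\
&|\partial^\gamma(m-m_A)(\xi)|\le C_\gamma|\xi|^{1-|\gamma|}\quad\text{for }\xi\in[-\pi,\pi]^N\setminus\{0\}\text{ and all }\gamma.\label{e:symb}
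\end{align}
With $\alpha_k=e^{i\xi_k}-1$, the symbol of $R_A^2$ is
\begin{equation}\label{e:RA}
-\frac{\alpha^TA\bar\alpha}{|\alpha|^2}
=-\frac{\sum_{k,l}a_{kl}\,[\sin\xi_k\sin\xi_l+(1-\cos\xi_k)(1-\cos\xi_l)]}{\sum_k(2-2\cos\xi_k)} .
\end{equation}
Numerator and denominator are smooth and equal $\xi^TA\xi$ and $|\xi|^2$ up to $O(|\xi|^4)$. Hence \eqref{e:RA} discretises $T_A$ with $\zeta=0$, and with constants that are uniform for $r(A)\le1$.

\begin{theorem}\label{T:general}
Let $r(A)=1$ and let $m$ discretise $T_A$. Then $\|T_m\|_{L^p\to L^p}\le p^*-1$ for $p^*\ge p_0$, where $p_0$ depends only on $N$, $\zeta$ and the constants $C_\gamma$. Equality holds if $A$ is balanced.
\end{theorem}

If $A$ has trace zero, $T_A$ is the principal value convolution with
\[
K_A(x)=\pi^{-N/2}\,\Gamma(\tfrac N2+1)\,\frac{x^TAx}{|x|^{N+2}} .
\]

\begin{corollary}\label{C}
If $p^*$ is large enough in terms of $N\ge2$, the following operators have norm exactly $p^*-1$ on $L^p(\Z^N)$:

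\textup{(a)} $2R_+^kR_+^l$ and $2R_+^kR_-^l$, for $k\ne l$;

\textup{(b)} convolution with $K_A(n)\mathbf 1_{n\ne0}$, for $A$ balanced of trace zero with $r(A)=1$.
\end{corollary}

Part (b) proves the off-diagonal and traceless cases of the conjecture of \cite{BKi} in this range of $p$. It also covers the kernel $\pi^{-1}(n_1+in_2)^{-2}$ on $\Z^2$.

The upper bounds come from a stronger bilinear estimate. Let $P$ be the Poisson kernel on $\R^N$, with $\hat P(\xi)=e^{-|\xi|}$. Put $Q=[-\frac12,\frac12)^N$ and $\Phi=P*\mathbf 1_Q$. Then $\Phi$ is even, and
\begin{equation}\label{e:Phi}
\int\Phi=1,\qquad \sum_{n\in\Z^N}\Phi(x-n)=1,\qquad \Phi(x)\ge c_N(1+|x|)^{-N-1}.
\end{equation}
Fix $\zeta\in\Z^N$. We extend finitely supported functions $f,g$ from $\Z^N$ to $\R^N$ by
\[
\tilde f(x)=\sum_nf(n)\Phi(x-n),\qquad \tilde g(x)=\sum_ng(n)\Phi(x-n-\zeta/2).
\]
The pairing $(\cdot,\cdot)$ is the $L^2$ inner product.

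\begin{theorem}\label{T:bil}
For every $M\ge1$ there is $\eps_0=\eps_0(M,N,\zeta)>0$ such that, if $1<p\le1+\eps_0$ and $r(A)\le1$,
\[
|(T_A\tilde f,\tilde g)|+M\sum_{n,\nu\in\Z^N}\frac{|f(n+\nu+\zeta)-f(n)|\,|g(n+\nu)-g(n)|}{(1+|\nu|)^{N+1}}
\le(p^*-1)\|f\|_p\|g\|_q .
\]
\end{theorem}

\section{The $p^*-1$ estimates}

\subsection{Representation formula}

\begin{lemma}\label{L:rep}
Let $r(A)\le1$ and let $m$ discretise $T_A$. There is a kernel $E$ with $|E(\nu)|\le M_0(1+|\nu|)^{-N-1}$ such that, for finitely supported $f$ and $g$,
\[
(T_mf,g)=(T_A\tilde f,\tilde g)+\frac12\sum_{n,\nu}E(\nu)\,\bigl(f(n)-f(n+\nu+\zeta)\bigr)\,\overline{\bigl(g(n+\nu)-g(n)\bigr)} .
\]
The constant $M_0$ depends only on $N$, $\zeta$ and the $C_\gamma$.
\end{lemma}

\begin{proof}
By Plancherel's theorem, $(T_A\tilde f,\tilde g)=(T_{\tilde m}f,g)$, where
\[
\tilde m(\xi)=\sum_{n\in\Z^N}\sigma(\xi+2\pi n),\qquad
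\sigma(\xi)=e^{i\zeta\cdot\xi/2}\,m_A(\xi)\,e^{-2|\xi|}\prod_k\Bigl(\frac{\sin(\xi_k/2)}{\xi_k/2}\Bigr)^2 .
\]
The function $\sigma$ satisfies \eqref{e:sym}, hence so does $\tilde m$. The term $n=0$ satisfies \eqref{e:symb}. The other terms sum to a smooth function on $[-\pi,\pi]^N$ that vanishes at $0$. Therefore $h=m-\tilde m$ is smooth on $\T^N\setminus\{0\}$, satisfies \eqref{e:sym}, and obeys $|\partial^\gamma h|\le C'_\gamma|\xi|^{1-|\gamma|}$.

Let $E$ be the kernel of $T_h$. Decompose $h$ smoothly into pieces supported where $|\xi|\sim2^{-j}$. After $N+2$ integrations by parts, the $j$th piece contributes at most $C2^{-j(N+1)}(1+2^{-j}|\nu|)^{-N-2}$ to $|E(\nu)|$. Summing over $j$ gives the stated decay. Moreover,
\[
\sum_\nu E(\nu)=h(0)=0,\qquad E(\nu)=E(-\nu-\zeta).
\]

Now expand the product in the double sum. After summation in $n$, the terms $f(n)\overline{g(n)}$ and $f(n+\nu+\zeta)\overline{g(n+\nu)}$ do not depend on $\nu$, so they contribute zero. By the symmetry of $E$, each of the other two terms contributes $(E*f,g)$.
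\end{proof}

\subsection{Bellman function: size and dissipation}

Throughout this subsection and the next, $1<p<2$ and $\eps=p-1$. Thus $p^*-1=1/\eps$ and $q\eps=p$. For $x,y,s\ge0$ put
\[
U(x,y)=(y-x)\Bigl(\frac{y+\eps x}{p}\Bigr)^{\eps},\qquad
b(x,s)=\sup_{y\ge0}\,\{ys-U(x,y)\},\qquad
Y(x,s)=\frac{x^p}p+\frac{s^q}q .
\]
The function $U$ is Burkholder's, rescaled. His majorisation inequality \cite{Bur} reads $U(x,y)\ge(y^p-x^p)/p$. Together with the choice $y=x$, it gives
\begin{equation}\label{e:bY}
0\le b\le Y .
\end{equation}
Dual functions of this kind are studied in \cite{BGO}.

We first need the Euclidean estimate in terms of $b$, for which we claim no novelty. For $A=A_B$ it follows from \cite{Iw}. To have it for all $A$, we include a proof by the Brezis--Strauss decomposition \cite{BS}, also known as partial balayage. This decomposition was used for weak type bounds in \cite{OSS}, and for the operators $T_A$ in \cite{BSD}. The auxiliary function $L$ below is due to Burkholder and \v Sver\'ak, and formula \eqref{e:mellin} is from \cite{BMS}.

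\begin{lemma}\label{L:eucl}
If $r(A)\le1$, $F\in L^p\cap L^2(\R^N)$ and $G\in L^q\cap L^2(\R^N)$, then
\[
\eps\,|(T_AF,G)|\le\int_{\R^N}b(|F|,|G|).
\]
\end{lemma}

\begin{proof}
For $\delta>0$ let $T_\delta=\sum a_{kl}\partial_k\partial_l(\delta-\Delta)^{-1}$, with Euclidean derivatives. This is a contraction of $L^2$, and it is bounded on $L^p$ by Mikhlin's theorem. Define
\[
L(x,y)=y^2-x^2\ \text{ if }x+y\le1,\qquad L(x,y)=1-2x\ \text{ if }x+y>1 .
\]
The two expressions differ by $y^2-(1-x)^2$. Hence $L\le1-2x$ everywhere, and $L\le y^2-x^2$ when $x\le1$. We claim that
\begin{equation}\label{e:L}
\int L(|F|,|T_\delta F|)\le0 .
\end{equation}

For $\eta>0$ let $\beta_\eta(z)=z/\sqrt{\eta^2+|z|^2}$. This is the gradient of the convex function $J_\eta(z)=\sqrt{\eta^2+|z|^2}-\eta$ on $\C=\R^2$. Consequently,
\begin{equation}\label{e:mono}
\Re\bigl((\delta-\Delta)v,\beta_\eta(v)\bigr)\ge0\qquad\text{for }v\in H^2(\R^N).
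\end{equation}
Minimising $\int\bigl(\frac12|\nabla v|^2+\frac\delta2|v|^2+J_\eta(v)-\Re F\bar v\bigr)$ over $H^1$ gives $u_\eta\in H^2$ with
\[
(\delta-\Delta)u_\eta+\beta_\eta(u_\eta)=F .
\]
By \eqref{e:mono}, $\|\beta_\eta(u_\eta)\|_2\le\|F\|_2$, so the $u_\eta$ are bounded in $H^2$. Along a sequence $\eta\to0$, we have $u_\eta\to u$ weakly in $H^2$ and almost everywhere, and $\beta_\eta(u_\eta)\to\mu$ weakly in $L^2$. The limits satisfy
\[
F=\mu+(\delta-\Delta)u,\qquad|\mu|\le1,\qquad\mu=u/|u|\ \text{ on }\Omega=\{u\ne0\}.
\]
In particular $|\Omega|\le\|\mu\|_2^2<\infty$. Pair this equation with $\beta_\eta(u)$, use \eqref{e:mono} and let $\eta\to0$. This yields $|\Omega|\le\int_\Omega|F|$.

The first and second derivatives of $u$ vanish almost everywhere off $\Omega$. There we thus have $F=\mu$ and $T_\delta F=T_\delta\mu$. Since $\|T_\delta\mu\|_2^2\le\|\mu\|_2^2=|\Omega|+\int_{\Omega^c}|\mu|^2$,
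\[
\int L(|F|,|T_\delta F|)\le\int_{\Omega^c}\bigl(|T_\delta\mu|^2-|\mu|^2\bigr)+\int_\Omega(1-2|F|)\le2|\Omega|-2\int_\Omega|F|\le0 .
\]
This is \eqref{e:L}.

Splitting the following integral at $t=x+y$ gives
\begin{equation}\label{e:mellin}
\int_0^\infty t^{p-1}L(x/t,y/t)\,dt=\frac2{p(2-p)}\Bigl(y-\frac x\eps\Bigr)(x+y)^\eps .
\end{equation}
With $|L|$ in place of $L$, the integral is $O((x+y)^p)$. We may therefore apply \eqref{e:L} to $F/t$ and integrate in $t$. The result is $\int U(|F|,\eps|T_\delta F|)\le0$. By the definition of $b$, it follows that $\eps\int|T_\delta F||G|\le\int b(|F|,|G|)$. Finally, $T_\delta F\to T_AF$ in $L^2$ as $\delta\to0$.
\end{proof}

Next we improve \eqref{e:bY} away from the curve $x^p=s^q$. A gap of this type underlies the stability results of \cite{BO}. What matters here is that its coefficient can be made large.

\begin{lemma}\label{L:size}
For every $\kappa\ge1$ there is $K\ge1$ such that, for all sufficiently small $\eps$,
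\[
\frac{Y(x,s)-b(x,s)}{\eps}\ge\kappa x^p+\frac14s^q\qquad\text{whenever }x^p\ge Ks^q\text{ or }s^q\ge Kx^p .
\]
\end{lemma}

\begin{proof}
With $\lambda=(y+\eps x)/p$ we have
\[
ys-U(x,y)=p\lambda s+px\lambda^\eps-p\lambda^p-\eps xs .
\]
Fix $R>0$ and take $\eps$ so small that $\theta=p-\eps R>0$. Young's inequality gives
\[
px\lambda^\eps\le R^{-\eps}x^p+\eps R\lambda^p,\qquad
p\lambda s\le\theta\lambda^p+\eps\theta^{-1/\eps}s^q .
\]
The terms in $\lambda^p$ cancel, so $b\le R^{-\eps}x^p+\eps\theta^{-1/\eps}s^q$. Hence
\[
\frac{Y-b}\eps\ge\frac{1/p-R^{-\eps}}\eps\,x^p+\Bigl(\frac1p-\theta^{-1/\eps}\Bigr)s^q .
\]
As $\eps\to0$, the two coefficients tend to $\log R-1$ and $1-e^{R-1}$. We use this for $R=R_0=e^{\kappa+2}$ and for $R=1/e$. For small $\eps$ we obtain
\[
\frac{Y-b}\eps\ge\max\Bigl\{(\kappa+\tfrac12)x^p-e^{R_0}s^q,\ \tfrac25s^q-3x^p\Bigr\}.
\]
The lemma follows with $K=\max\{2e^{R_0}+1,\,7(\kappa+3)\}$.
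\end{proof}

Near the curve $x^p=s^q$ we use the convexity of $Y$ instead. For $z,w\in\C$ let
\[
D_p(z)=\frac{|z|^p-1-p\Re(z-1)}\eps,\qquad D_q(w)=|w|^q-1-q\Re(w-1).
\]

\begin{lemma}\label{L:conv}
If $H\ge1$ and $q\ge H^2e^{4H}$, then $H|z-1||w-1|\le D_p(z)+D_q(w)$ for all $z,w\in\C$.
\end{lemma}

\begin{proof}
Put $a=|z-1|$, $c=|w-1|$ and $u=Hc$. The Hessian of $|z|^p$ is at least $p\eps|z|^{p-2}$ times the identity, and $|1+t(z-1)|\le1+ta$. Taylor's formula therefore gives
\[
D_p(z)\ge\frac{(1+a)^p-1-pa}{\eps}.
\]
Young's inequality for the product $(1+a)(1+u/q)$ can be rewritten as
\[
au\le\frac{(1+a)^p-1-pa}\eps+\Bigl(1+\frac uq\Bigr)^q-1-u .
\]
So it suffices to show that $(1+u/q)^q-1-u\le D_q(w)$. From $|w|^q\ge1+\frac q2(|w|^2-1)$ we get $D_q(w)\ge\frac q2c^2$.

If $c\le4$, then
\[
(1+u/q)^q-1-u\le e^u-1-u\le\tfrac12H^2e^{4H}c^2\le\tfrac q2c^2 .
\]
If $c\ge4$, we average two lower bounds for $D_q$ and find
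\[
D_q(w)\ge\tfrac12\bigl(|w|^q-1-qc\bigr)+\tfrac q4c^2\ge\tfrac12|w|^q .
\]
In this case $|w|\ge3c/4$. Since $q\ge4H$, we have $1+u/q\le c/2\le\frac23|w|$. Thus $(1+u/q)^q\le\frac12|w|^q$.
\end{proof}

The two lemmas combine into the key estimate. It says that in passing from $b$ to $Y$ we can afford one martingale step with an arbitrarily large multiplier $M$.

\begin{lemma}\label{L:step}
For every $M\ge1$ there is $\eps_1>0$ such that the following holds for $\eps\le\eps_1$. If $X\in L^p$ and $Z\in L^q$ are complex random variables on a common probability space, then
\[
b(|\E X|,|\E Z|)+\eps M\,\E\bigl[|X-\E X|\,|Z-\E Z|\bigr]\le\frac{\E|X|^p}p+\frac{\E|Z|^q}q .
\]
\end{lemma}

\begin{proof}
Write $x=|\E X|$, $s=|\E Z|$ and $I=\E[|X-\E X||Z-\E Z|]$. We must prove $MI\le S_1+S_2+S_3$, where
\[
S_1=\frac{\E|X|^p-x^p}{p\eps},\qquad S_2=\frac{\E|Z|^q-s^q}{p},\qquad S_3=\frac{Y(x,s)-b(x,s)}\eps .
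\]
All three are nonnegative. Let $\kappa=(8M)^2$, let $K$ be given by Lemma~\ref{L:size}, and let $H=2KM$. Take $\eps$ so small that Lemmas \ref{L:size} and \ref{L:conv} apply and $p\eps\le1/\kappa$.

Suppose first that $x^p\ge Ks^q$ or $s^q\ge Kx^p$. Then Lemma~\ref{L:size} gives
\[
S_1+S_2+S_3\ge\kappa\,\E|X|^p+\tfrac14\E|Z|^q\ge\kappa^{1/p}4^{-1/q}\|X\|_p\|Z\|_q\ge4M\|X\|_p\|Z\|_q .
\]
By H\"older's inequality, $I\le4\|X\|_p\|Z\|_q$, so this case is done.

Otherwise $x,s>0$ and $xs\le K\min\{x^p,s^q\}$. Apply Lemma~\ref{L:conv} to $z=X/\E X$ and $w=Z/\E Z$, and take expectations. The linear terms disappear, and
\[
HI\le p\,xs\Bigl(\frac{S_1}{x^p}+\frac{S_2}{s^q}\Bigr)\le2K(S_1+S_2).
\]
Since $H=2KM$, the proof is complete.
\end{proof}

\subsection{Bilinear embedding}

\begin{proof}[Proof of Theorem \ref{T:bil}]
We may assume $\|f\|_p=\|g\|_q=1$. Put $\omega(\nu)=(1+|\nu|)^{-N-1}$ and
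\[
\mathcal Q(n)=\sum_\nu\omega(\nu)\,|f(n+\nu+\zeta)-f(n)|\,|g(n+\nu)-g(n)| .
\]
Fix $n\in\Z^N$ and $x\in n+Q$. By \eqref{e:Phi}, the weights $\lambda(l)=\Phi(x-l)$ and $\lambda'(l)=\Phi(x-l-\zeta/2)$ are probability measures on $\Z^N$. The mean of $f$ under $\lambda$ is $\tilde f(x)$, and the mean of $g$ under $\lambda'$ is $\tilde g(x)$.

On $\Z^N\times\Z^N$ consider the measure
\[
\varpi=\sum_\nu\omega(\nu)\,(\delta_n+\delta_{n+\nu+\zeta})\otimes(\delta_n+\delta_{n+\nu}).
\]
The triangle inequality gives
\[
\mathcal Q(n)\le\int|f(l)-\tilde f(x)|\,|g(l')-\tilde g(x)|\,d\varpi(l,l').
\]
By the lower bound in \eqref{e:Phi}, the marginals of $\varpi$ are at most $C\lambda$ and $C\lambda'$, for some $C=C(N,\zeta)\ge1$. Hence $\varpi/C$ is dominated by a probability measure with marginals $\lambda$ and $\lambda'$. Indeed, it suffices to add the product of the two missing marginals, divided by their common mass, if that mass is not zero.

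Apply Lemma~\ref{L:step} on this probability space, with $CM$ in place of $M$, to $X=f(l)$ and $Z=g(l')$. For $\eps$ small in terms of $CM$ only, we get
\[
b(|\tilde f(x)|,|\tilde g(x)|)+\eps M\mathcal Q(n)\le
\frac1p\sum_l\Phi(x-l)|f(l)|^p+\frac1q\sum_l\Phi(x-l-\zeta/2)|g(l)|^q .
\]
Integrate over $x\in n+Q$ and sum over $n$. The right side becomes $1/p+1/q=1$. Lemma~\ref{L:eucl} then gives
\[
\eps\,|(T_A\tilde f,\tilde g)|+\eps M\sum_n\mathcal Q(n)\le1 ,
\]
which is the assertion because $1/\eps=p^*-1$.
\end{proof}

\subsection{Proof of the upper bounds}

We recall the homomorphism theorem for multipliers \cite[Appendix B]{EG}. Let $\Gamma$ be a product of finitely many copies of $\R$ and of cyclic groups. Let $\rho:\hat\Gamma\to\T^N$ be a continuous homomorphism, and let $\xi^0\in\T^N$. For continuous $m$, the multiplier
\begin{equation}\label{e:transf}
\chi\mapsto m(\xi^0+\rho(\chi))\quad\text{has norm at most }\|T_m\|_{L^p\to L^p}\text{ on }L^p(\Gamma).
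\end{equation}
Multiplier bounds persist under bounded almost everywhere limits. Passing to Fej\'er means, we see that \eqref{e:transf} also holds for bounded $m$ that are continuous at $\xi^0+\rho(\chi)$ for almost every $\chi$.

\begin{proof}[Upper bound in Theorem \ref{T:general}]
For $p$ close to $1$, combine Lemma~\ref{L:rep} with Theorem~\ref{T:bil}, taking $M=\max\{1,M_0\}$. For large $p$, use duality. The adjoint of $T_m$ has symbol $\bar m$, which discretises $T_{\bar A}$ with $-\zeta$ in place of $\zeta$.
\end{proof}

\begin{proof}[Upper bound in Theorem \ref{T:main}]
Normalise $r(A)=1$. Apply Theorem~\ref{T:general} to $R^2_{A\oplus0}$ on $\Z^{N+1}$; the resulting threshold depends only on $N$. The dual of $\G$ is a closed subgroup of $\T^N$. Use \eqref{e:transf} with $\rho(\xi)=(\xi,0)$ and $\xi^0=(0,\eta)$, where $0<\eta<1$. It shows that
\[
-\frac{\alpha^TA\bar\alpha}{|\alpha|^2+4\sin^2(\eta/2)}
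\]
has norm at most $p^*-1$ on $L^p(\G)$. As $\eta\to0$, this converges boundedly to the symbol of $R_A^2$, including its value $0$ at the origin.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We check the hypotheses of Theorem~\ref{T:general}, whose equality case is proved in Section~\ref{S:sharp}.

(a) The symbol of $2R_+^kR_\pm^l$ is
\[
-e^{i(\xi_k\pm\xi_l)/2}\,\frac{2\sin(\xi_k/2)\sin(\xi_l/2)}{\sum_j\sin^2(\xi_j/2)} .
\]
It discretises $T_A$ for the balanced matrix $A=e_ke_l^T+e_le_k^T$, with $\zeta=e_k\pm e_l$.

(b) Let $\varphi$ be smooth, radial, equal to $1$ near $0$, and supported in the open unit ball. The smooth function $k_A=(1-\varphi)K_A$ restricts to the given kernel on $\Z^N$. Its Fourier transform differs from $m_A$ by a smooth function, and decays rapidly at infinity together with its derivatives. Periodising, we find that the lattice symbol is even, smooth off the origin, and equal to $m_A+h_A$ near $0$ with $h_A$ smooth.

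The number $h_A(0)$ is linear in $A$. It is invariant under conjugation of $A$ by signed permutation matrices. The average of these conjugates is zero because $A$ has trace zero. So $h_A(0)=0$ and \eqref{e:symb} holds, with constants uniform in $A$ by linearity.
\end{proof}

\section{Growth with the dimension}

The idea is that $R_A^2$ contains a Walsh multiplier with arbitrary signs.

\begin{proof}[Proof of Theorem \ref{T:dim}]
For $N\le5$, part (a) holds with $A$ the identity. Let $N\ge6$, and let $n=4^d$ be the largest power of $4$ not exceeding $N-2$. Then $n\ge N/6$.

Give $V=(\Z/2\Z)^{2d}$ its uniform probability measure, and let $\chi_k(l)=(-1)^{k\cdot l}$ for $k,l\in V$. The standard bent function $\sigma(l)=(-1)^{l_1l_2+\dots+l_{2d-1}l_{2d}}$ satisfies
\[
\sigma=n^{-1/2}\sum_k\sigma(k)\chi_k .
\]
This is immediate for $d=1$, and follows in general by taking products. Regard the $\chi_k$ as orthogonal vectors in $\R^n$ and set
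\[
A_1=\frac1n\sum_{k\ne0}\sigma(k)\chi_k\chi_k^T,\qquad A=A_0\oplus A_1\oplus0 ,
\]
where $A_0$ is either the $2\times2$ zero matrix or $A_B$. The eigenvalues of $A_1$ lie in $\{0,1,-1\}$, so $r(A)\le1$.

Apply \eqref{e:transf} on $\Gamma=\R^2\times V$, with $\xi^0=0$ and
\[
\rho(\xi,k)=\bigl(\eta\xi,\ (\pi\,k\cdot l)_{l\in V},\ 0\bigr).
\]
The middle block of the vector $\alpha$ in \eqref{e:RA} is then $\chi_k-\chi_0$. For $k\neq0$ we have
\[
|\chi_k-\chi_0|^2=2n,\qquad (\chi_k-\chi_0)^TA_1(\chi_k-\chi_0)=n\sigma(k).
\]
Let $\eta\to0$ and change the sign. We obtain an operator $T$ on $L^p(\Gamma)$ with $\|T\|\le\|R_A^2\|$. Its symbol is $\sigma(k)/2$ for $k\ne0$, and $\xi^TA_0\xi/|\xi|^2$ for $k=0$.

Let $\mathbb D$ be the unit disc, and put
\[
\psi=\sigma-n^{-1/2},\qquad \psi'=\frac1{2\sqrt n}\sum_{k\ne0}\chi_k .
\]
Then
\begin{equation}\label{e:gadget}
T(\mathbf 1_{\mathbb D}\otimes\psi)=\mathbf 1_{\mathbb D}\otimes\psi',\qquad|\psi|\le\frac32,\qquad\psi'(0)=\frac{n-1}{2\sqrt n}\ge\frac38\sqrt n .
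\end{equation}

(a) Take $A_0=0$. For $p\ge2$, \eqref{e:gadget} gives $\|T\|\ge\frac14n^{1/2-1/p}\ge\frac1{10}N^{1/2-1/p}$. The case $p<2$ follows because $R_A^2$ is self-adjoint.

(b) Take $A_0=A_B$ and $p>2$. On functions of $z\in\R^2=\C$ alone, $T$ is the Euclidean Beurling--Ahlfors transform, which maps $\bar\partial w$ to $\partial w$. We use the radial stretchings of Lehto \cite{Leh}: for $1/p<t<1$, let $w(z)=z$ on $\mathbb D$ and $w(z)=z|z|^{-2t}$ outside. Put
\[
f=\bar\partial w+\frac2{3(p-1)}\,\mathbf 1_{\mathbb D}\otimes\psi,\qquad\text{so that}\qquad
Tf=\partial w+\frac2{3(p-1)}\,\mathbf 1_{\mathbb D}\otimes\psi' .
\]
Outside $\mathbb D$ we have $|f|=t|z|^{-2t}$ and $|Tf|=(1-t)|z|^{-2t}$. The integral of $|Tf|^p-(p-1)^p|f|^p$ over that region is
\[
\pi\,\frac{(1-t)^p-(p-1)^pt^p}{tp-1}\ \longrightarrow\ -\pi p\Bigl(1-\frac1p\Bigr)^{p-1}\ge-\frac{\pi p}2\qquad\text{as }t\downarrow\frac1p .
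\]
On $\mathbb D\times V$ we have $(p-1)|f|\le1$. On $\mathbb D\times\{0\}$, which has measure $\pi/n$, we have $|Tf|\ge1+\sqrt n/(4p)$. As $1+p/2\le p$, it follows that $\|T\|>p-1$ whenever
\[
\Bigl(1+\frac{\sqrt n}{4p}\Bigr)^p>np .
\]
Choose $p=2^{\sqrt n/4}/(2n)$, which exceeds $\sqrt n$ for large $n$. Since $1+x\ge2^x$ on $[0,1]$, the left side is at least $2^{\sqrt n/4}=2np$. Hence $p_N>2^{\sqrt n/4}/(2n)$, and (b) follows from $N/6\le n\le N$.
\end{proof}

\section{Sharpness}\label{S:sharp}

It remains to prove the equality statements in Theorems \ref{T:main} and \ref{T:general}. Let $A$ be balanced with $r(A)=1$, and let $m$ discretise $T_A$. After multiplying by a unimodular constant, we have unit vectors $v,v'$ with $v^TAv=1$ and $v'^TAv'=-1$. They are extremal for the quadratic form of $\Re A$, so they are orthogonal eigenvectors of $\Re A$.

Apply \eqref{e:transf} on $\R^2$ with $\rho(\xi)=\eta(\xi_1v+\xi_2v')$, and let $\eta\to0$. The multiplier $m_A(\xi_1v+\xi_2v')$ thus has norm at most $\|T_m\|$. It is even, so its complex conjugate has the same norm. Its real part therefore also has norm at most $\|T_m\|$. This real part is $(\xi_2^2-\xi_1^2)/|\xi|^2$, whose norm is $p^*-1$ by \cite{NV,GMS}. Hence
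\[
\|T_m\|_{L^p\to L^p}\ge p^*-1\qquad\text{for every }1<p<\infty .
\]
This completes the proofs.

\medskip
\noindent\emph{Remark.} The quasiconvexity theorem of \cite{Iw} has no literal analogue for $B$, so the remaining exponents cannot be reached simply by discretising it. Let $1<p<2$ and $W(x,y)=(y-x/\eps)(x+y)^\eps$. With $\tau=a+y$, Taylor's formula gives
\begin{multline*}
W(1+a,y)=W(1,0)-qa+\frac p2(y^2-a^2)+\frac{p(2-p)}6\,\tau^2(a-2y)\\
-\frac{p(2-p)(3-p)}{24}\,\tau^3(a-3y)+O\bigl((|a|+y)^5\bigr).
\end{multline*}
On $(\Z/2\Z)^2$ take $f=(-1)^{n_1}+(-1)^{n_2}+t(-1)^{n_1+n_2}$ with $t=2/\sqrt3$. The pair $(a,y)=(f,|Bf|)$ takes the values $(t+2,t)$, $(t-2,t)$, $(-t,2t)$ and $(-t,2t)$. The terms of order one, two and three then have mean zero, while $\tau^3(a-3y)<0$ at all four points. So the mean of $W(1+\lambda f,\lambda|Bf|)$ exceeds $W(1,0)$ for small $\lambda>0$. In the Euclidean plane this is impossible by \cite{Iw}.

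\end{document}
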